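\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\renewcommand{\paragraph}[1]{\vspace{.2 cm} \noindent \textbf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Optimal History-Independent Open Addressing\\ at High Load Factors by Coat Checking}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A hash table is \emph{strongly history independent} if its memory is a function of its current keys and its random bits. At load factors bounded away from $1$, such tables have long been known to support constant-time operations. At load factor $1-\epsilon$, the cost of history independence has remained open. In particular, it has not been known whether a history-independent open-addressed table can combine constant-time queries with $\polylog(\epsilon^{-1})$-time updates.

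We present \emph{coat-check hashing}, a strongly history-independent open-addressed hash table that:
\begin{itemize}
\item works at every load factor, up to and including $1$;
\item answers both positive and negative queries in $O(1)$ expected time;
\item performs insertions and deletions in $O(\log \epsilon^{-1})$ expected time, or in $O(\log N)$ expected time if all $N$ slots may be filled.
\end{itemize}
We also show that the update time is optimal, even among tables with arbitrarily slow queries and unlimited metadata. The construction builds on the core hash table that Kuszmaul and Mitzenmacher introduced for cuckoo hashing.
\end{abstract}

\section{Introduction}

The layout of an ordinary hash table records a good deal about its past, such as which of two colliding keys arrived first. \defn{History independence} \cite{Mic97,NT01} asks that the memory of a data structure reveal only its present contents. The strong form of the property protects against an observer who sees the memory several times. For dictionaries, it amounts to requiring that each set of keys have one canonical layout once the random bits are fixed \cite{HHM05}.

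Naor and Teague \cite{NT01} gave a strongly history-independent hash table for insertions and queries. Blelloch and Golovin \cite{BG07} showed that linear probing, with a canonical rule for resolving collisions, supports deletions too. At load factor $1-\Omega(1)$, this gives $O(1)$ expected time per operation. At load factor $1-\epsilon$, however, it inherits the behavior of linear probing: queries take time $\Omega(\epsilon^{-1})$ and updates take time $\Theta(\epsilon^{-2})$.

Without history independence, far better bounds are possible. Bender, Kuszmaul, and Zhou \cite{BKZ24} achieve $O(1)$-time queries and $O(\log\log\epsilon^{-1})$-time updates. A history-independent table cannot match this, because Kuszmaul \cite{Kus23} proved that its updates must move $\Omega(\log\epsilon^{-1}/\log\log\epsilon^{-1})$ keys in expectation. It is natural to ask how close one can get, and there are three things to aim for:
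\begin{itemize}
\item \textbf{Goal 1:} Support every load factor $1-\epsilon$, with no per-key metadata.
\item \textbf{Goal 2:} Perform insertions and deletions in time roughly $\log\epsilon^{-1}$.
\item \textbf{Goal 3:} Answer queries in $O(1)$ expected time, however small $\epsilon$ is.
\end{itemize}

There are two partial results. Berger, Kuszmaul, Polak, Tidor, and Wein \cite{BKP22} give a canonical assignment of keys to slots in which an update \emph{moves} $O(\log\epsilon^{-1})$ keys. This bounds neither the time to find a key in the array nor the time to work out which keys should move. Very recently, Krapivin and Kuszmaul \cite{KK26} obtained $O(\log\epsilon^{-1})$ worst-case time for all operations. The basic version of their table, for the single regime $\epsilon=\Theta(N^{-1/4})$, is designed to be history independent, and its queries scan two bins of $\Theta(\log N)$ slots. To our knowledge, no previous history-independent table meets Goals 1 and 2 together, or Goals 2 and 3 together, in the open-addressing model.

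The main difficulty comes from deletions. When a slot is freed, the canonical layout names a specific key that must move into it. That key may have been displaced to anywhere in the array, and there is no room for a pointer to it.

\paragraph{This Paper: coat-check hashing.} We meet all three goals with a data structure that we call \defn{coat-check hashing}. Throughout, $N$ is the number of slots, $M\le N$ is the maximum number of keys, and $\epsilon=\max\{N-M,1\}/N$ is at most $1/2$.

\begin{theorem}[Restated later as Theorem \ref{thm:main}]\label{thm:intro}
There is a strongly history-independent open-addressed hash table that:
\begin{itemize}
\item stores any set of at most $M$ keys in an array of $N$ slots, together with two counters;
\item answers any query, positive or negative, in expected time $O(1)$;
\item performs any insertion or deletion in expected time $O(\log\epsilon^{-1})$.
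\end{itemize}
\end{theorem}

For example, at load factor $1-1/\log N$, updates take time $O(\log\log N)$. With $M=N$, they take time $O(\log N)$. Queries take constant time in both cases, and the table never declares failure. We assume fully random hash functions and an oblivious sequence of operations. When fewer than $M$ keys are present, some of the unused slots hold numbered tombstones (see Section \ref{sec:prelim}).

A short argument removes the $\log\log\epsilon^{-1}$ factor from the lower bound of \cite{Kus23}, and so shows that Theorem \ref{thm:intro} is tight.

\begin{theorem}[Restated later as Theorem \ref{thm:lower}]
If the universe has at least $2M$ keys, then every strongly history-independent table with $N$ slots has an update that moves $\Omega(\log\epsilon^{-1})-O(1)$ keys in expectation.
\end{theorem}

Thus, with constant-time queries, history independence raises the optimal update time of open addressing from $\Theta(\log\log\epsilon^{-1})$ to exactly $\Theta(\log\epsilon^{-1})$.

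Our starting point is the key idea of bubble-up cuckoo hashing, due to Kuszmaul and Mitzenmacher \cite{KM25}. There, a key that fails to find room is promoted into a \emph{core} hash table. The core shares its slots with the main table and takes priority over it. Two facts make the core easy to analyze: a counting argument shows that it is never too full, and its hash values are still fresh when a key enters it.

We use a chain of such cores. The array is cut into levels, and the keys that do not fit in one level form the core of the next. Fresh hash values are just what make a promoted key hard to retrieve, so we change what gets hashed. When a block of slots gives up some keys, it issues them \emph{tickets} numbered $1,2,\ldots$, and the core hashes the ticket in place of the key. The core still sees fully random inputs. But the block can now reclaim its keys, as at a coat check, by presenting its tickets in order.

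Section \ref{sec:basic} develops this idea in a simple form that achieves $\polylog N$ time. Section \ref{sec:advanced} reduces the work per level to $O(1)$ and proves Theorem \ref{thm:intro}. Section \ref{sec:lower} proves the lower bound.

\section{Related Work}

Canonical layouts for hash tables go back to the ordered hashing of Amble and Knuth \cite{AK74}. After \cite{NT01,BG07}, Naor, Segev, and Wieder \cite{NSW08} gave a history-independent cuckoo hash table for load factors below $1/2$, and Attiya et al.\ \cite{ABF25} studied the concurrent setting. Bender, Kuszmaul, Shi, and Silver \cite{BKSS26} gave history-independent two-choice load balancing with small recourse. We use their convention of padding the input with dummy elements.

Geometrically shrinking levels appear in filter hashing \cite{FPSS05} and in elastic and funnel hashing \cite{FKK24}, all of which are insertion-only. The closest structure to ours is the braided cuckoo hashing of Krapivin and Kuszmaul \cite{KK26}. It keeps all levels but the last completely full, fills about half of each level with keys forwarded from the previous one, and implements deletions by pulling keys back. Our levels follow the same plan. They make pulling back possible by letting each bin forward to only three others, and they control the resulting correlations with a butterfly-like wiring and bins of logarithmic size. Tickets remove these correlations, which is what lets us use blocks of constant size. Their time bounds are worst-case with high probability and ours are in expectation, so neither theorem implies the other.

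We take two devices from rainbow hashing \cite{BKZ24}. One is to assign a few keys to the high nodes of a tree, so that they can absorb the fluctuations below. The other is to encode a bit in the relative order of two keys, which is also standard in implicit data structures \cite{Mun86}.

Finally, if history independence is dropped and queries may choose their probes adaptively, then constant time is possible even at load factor $1$ \cite{BKZ25}. Our lower bound applies regardless of how queries work.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.} Logarithms are base $2$. We write $(y)^+=\max\{y,0\}$, and $\|V\|_p=\E[|V|^p]^{1/p}$ for a random variable $V$. In bounds on $\|V\|_p$, the number $p\ge1$ is a constant on which the hidden constants may depend. An event holds \defn{with high probability} if it fails with probability $O(N^{-c})$, where the constant $c$ can be made as large as we like.

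\paragraph{Open-addressing terminology.} Keys are indivisible, come from an ordered universe, and occupy one slot each. A query for $x$ inspects slots in an order that depends only on $x$ and the hash functions, until it can determine the answer. Updates may rearrange the array, and they erase any scratch memory before returning. We assume constant-time access to independent, fully random hash functions with prescribed output distributions. Parameters that depend only on $N$ and $M$ are precomputed, and the one-time cost of creating an empty table is not counted. A table is \defn{strongly history independent} if, between operations, its memory is determined by its set of keys and its hash functions.

For the upper bound, we assume that $N>2^{30}$, since otherwise a sorted array will do. We also assume that $N-M\le N/8$, which can be arranged by increasing $M$.

\paragraph{Placeholders.} We reserve values $\bot_1,\ldots,\bot_M$, which serve as numbered tombstones and are hashed and compared like keys. When the key set is $S$, the table stores $|S|$ in a counter and stores the $M$ \defn{items} $S\cup\{\bot_1,\ldots,\bot_{M-|S|}\}$ in the array. An insertion removes the last placeholder and adds the key, and a deletion does the reverse. (Redundant updates are first detected by a query.) It therefore suffices to define a canonical layout for each set of $M-1$ or $M$ items, and to show how to add or remove one item.

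\paragraph{Background machinery.} We use the usual Chernoff bounds. In particular, a sum of independent indicators with mean $\mu$ is at most $(1-\delta)\mu$ with probability at most $e^{-\delta^2\mu/2}$, and it has $p$-norm $O(1+\mu)$.

We also use two standard facts about linear probing \cite{Knu98,BG07}. Suppose that fewer than $n$ objects, each with a \defn{home} slot, are inserted in a fixed order into a cyclic array of $n$ slots. A \defn{run} is a maximal interval of occupied slots.

\begin{proposition}\label{prop:lp}
(a) The set of occupied slots does not depend on the insertion order. An additional object adds to this set the first unoccupied slot at or after its home. (b) The objects stored in a run are exactly those whose homes lie in the run, and they are arranged as if they had been inserted alone.
\end{proposition}

Our running times will be polynomials in several dependent random variables. Call a nonnegative random variable $V$ \defn{tame} if $\|V\|_p=O(1)$ for every constant $p$, uniformly over $N$, $M$, the items, and the level under discussion. For example, $V$ is tame if $\Pr[V\ge s]=O(e^{-\Omega(\log^2 s)})$. The following closure properties, proven in Appendix \ref{app:tame}, need no independence.

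\begin{proposition}\label{prop:tame}
(a) The sum and the product of two tame variables are tame. (b) Suppose that $K$ is tame and that $Y_0,Y_1,\ldots\ge0$ satisfy $\|Y_s\|_p=O((s+1)^2)$ for every constant $p$. Then $\sum_{s\le K}Y_s$ is tame.
\end{proposition}

\section{Warmup: The Basic Coat-Check Algorithm}\label{sec:basic}

We first prove a weaker result. The levels, the tickets, and both lemmas of this section will be reused in Section \ref{sec:advanced}.

\begin{theorem}\label{thm:basic}
Suppose $N-M\ge N^{3/4}$. With high probability, the basic coat-check algorithm maintains a canonical layout over any polynomially long sequence of operations, spending $\polylog N$ time on each.
\end{theorem}

\paragraph{Levels and classes.} We cut the array from left to right into \defn{levels} $1,\ldots,\ell$. Set $R_1=N$. As long as $R_i>\max\{4(N-M),2^{30}\}$, let the size $n_i$ of level $i$ be the largest power of two that is at most $R_i/4$, and set $R_{i+1}=R_i-n_i$. At the first index $\ell$ where this condition fails, set $n_\ell=R_\ell$. Levels $i,\ldots,\ell$ form \defn{suffix} $i$, which has $R_i$ slots. We have
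\begin{equation}\label{eq:levels}
n_i>R_i/8,\qquad n_i>2^{27},\qquad \tfrac34R_i\le R_{i+1}<\tfrac78R_i,\qquad 2\le\ell=O(\log\epsilon^{-1}).
\end{equation}

We would like the core of level $i$ to hold about $t_i$ items, where $t_1=0$, $t_i=n_i/2$ for $1<i<\ell$, and $t_\ell=n_\ell-(N-M)$. For $i<\ell$, set $k_i=n_i+t_{i+1}-t_i$. Then
\begin{equation}\label{eq:targets}
t_{i+1}\ge n_i/4,\qquad \tfrac34n_i\le k_i\le R_i,\qquad \textstyle\sum_{i<\ell}k_i=M.
\end{equation}
To see the first inequality, note that if $i+1<\ell$ then $R_{i+1}\ge3n_i$, and so $n_{i+1}\ge n_i/2$. If $i+1=\ell$, then $t_\ell=R_i-n_i-(N-M)\ge R_i/2$. The other two statements follow from the definition of $k_i$.

Each item hashes to a \defn{class} $i<\ell$, chosen with probability $k_i/M$. It then hashes to an \defn{address}, which is an interval of slots in level $i$ called a \defn{block}. We write $K_B$ for the number of items with address $B$.

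\paragraph{Tickets and the core.} The items with address $B$ that are not stored in $B$ form an ordered \defn{list} $L_B$. The $r$-th entry of $L_B$ holds the \defn{ticket} $(B,r)$, and we call $r$ the \defn{rank} of the ticket.

Let $a$ be a power of two, to be chosen. The \defn{home positions} of a level with $n$ slots are the $\lfloor n/a\rfloor$ slots at offsets $0,a,\ldots,(\lfloor n/a\rfloor-1)a$. If $B$ is in level $i$, then each pair $(B,r)$ hashes to a uniformly random home position $g(B,r)$ in level $i+1$. The issued tickets are inserted into level $i+1$ in lexicographic order by linear probing, wrapping around within the level. Each ticket's slot is then given to the item that holds the ticket. These items form the \defn{core} of level $i+1$, and they are placed before any other item of that level. From now on, a run means a run of core slots.

Level $i$ \defn{fails} if it is sent at least $n_i$ tickets, or if $i<\ell$ and it ends up with an empty slot. It is \defn{reached} if no earlier level fails.

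\paragraph{Reading a list.} Tickets are not written down anywhere, but they can be recovered. Core items are recognizable from their class, so we can scan the run containing a given slot. Suppose that the run contains $u$ items with address $B$. The issued tickets of $B$ have ranks $1,\ldots,|L_B|$. By Proposition \ref{prop:lp}(b), the $u$ tickets in the run must therefore be those with the $u$ smallest values of $r$ for which $g(B,r)$ lies in the run. Once we have found all the tickets of the run in this way, we replay their insertions to learn which slot belongs to which ticket. We call this \defn{decoding} the run.

Let $W(B,r)$ be one plus the sum of the ranks of the tickets in the run containing $g(B,r)$. (If that slot is not in the core, the run is empty.) Decoding the run takes time polynomial in $W(B,r)$. To read $L_B$, we decode the runs at $g(B,1),g(B,2),\ldots$ until we come to a ticket that has not been issued. This takes time polynomial in
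\[
\Gamma(B):=\sum_{r=1}^{K_B+1}W(B,r).
\]

\paragraph{The basic coat-check algorithm.} Take $a=\Theta(\log N)$, with a large hidden constant. The blocks of a level $i<\ell$ are its aligned intervals of $a$ slots, and addresses are uniform among them. We lay out the levels in order, starting each with its core. Each block stores as many of its smallest items as fit in its non-core slots, in increasing order. Its other items form its list, also in increasing order.
\begin{itemize}
\item To \textbf{query} $x$, scan its block and read the block's list.
\item To \textbf{add} $x$, recompute its block. The block is full, so its list grows by one entry and it issues one new ticket. The new ticket takes one slot from one block of the next level. Recompute that block in turn, and continue until level $\ell$.
\item To \textbf{remove} $x$, do the reverse. The block's list shrinks by one entry and its last ticket is withdrawn. This returns one slot to one block of the next level, and so on.
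\end{itemize}

\paragraph{Analysis.} Fix a set $X$ of $M-1$ or $M$ items. Since we will later need to follow the item $x$ that is being queried or updated, we fix such an $x$ as well, which may or may not be in $X$. All of our lemmas about $X$ hold conditioned on any address for $x$.

Let $T_i$ be the number of tickets sent to level $i$. Let $A_i$ and $Z_i$ count the items of $X\setminus\{x\}$ whose class is exactly $i$ and at least $i$, respectively, and let $z_i=\sum_{i\le i'<\ell}k_{i'}$. Call level $i$ \defn{typical} if $t_i\le 3n_i/4$ and if both $|Z_i-z_i|$ and $|Z_{i+1}-z_{i+1}|$ are at most $n_i/400$.

The first lemma shows that the size of a core is dictated by counting alone, so that errors do not accumulate from level to level.

\begin{lemma}\label{lem:count}
Level $i$ is typical with probability $1-O(e^{-\Omega(n_i)})$. If it is reached and typical, then $|T_i-t_i|\le n_i/200$ and, for $i<\ell$, $|A_i-k_i|\le n_i/200$. In that case each home position is the home of at most $0.8a$ tickets in expectation, provided that $a\le n_i/100$.
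\end{lemma}
\begin{proof}
The definition of $k_i$ telescopes to give $t_i=M-z_i-(N-R_i)$. In particular, $z_{i+1}\le z_i\le R_i<8n_i$. The variables $Z_i$ and $Z_{i+1}$ are binomial, with means within $2$ of $z_i$ and $z_{i+1}$, so a Chernoff bound applies to each. The condition $t_i\le3n_i/4$ can be violated only if $i=\ell$ and $n_\ell\le2^{30}$, in which case the first claim is trivial.

If level $i$ is reached, then the $N-R_i$ slots before it are filled with items of class less than $i$, and all other such items hold tickets for level $i$. The number of items of class less than $i$ is within $2$ of $M-Z_i$. Hence $|T_i-t_i|\le|Z_i-z_i|+2\le n_i/200$. The bound on $A_i$ follows from $A_i=Z_i-Z_{i+1}$. Finally, at most $0.755n_i$ tickets are spread over at least $0.99n_i/a$ home positions.
\end{proof}

The second lemma is our version of the core independence property of \cite{KM25}. Let $\F_i$ consist of the classes of all items, the addresses of the items of class less than $i$, and the values of $g$ that lie in levels before $i$.

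\begin{lemma}[Core Independence for Tickets]\label{lem:indep}
The information $\F_i$ determines whether level $i$ is reached, whether it is typical, and, if it is reached, which tickets are sent to it. Conditioned on $\F_i$, the values of $g$ in level $i$ and the addresses of the class-$i$ items other than $x$ are independent, with their original distributions.
\end{lemma}
\begin{proof}
The layouts and the lists of levels $1,\ldots,i-1$ are computed from $\F_i$ alone, and typicality depends only on classes. The remaining hash values are not part of $\F_i$.
\end{proof}

We can now prove Theorem \ref{thm:basic}. Every level has $\Omega(N^{3/4})$ slots, so with high probability every level is typical. Suppose that level $i$ is reached, and condition on $\F_i$. By a Chernoff bound, with high probability each home position receives fewer than $a$ tickets. Thus each run begins at a home position and ends before the next one.

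For $i<\ell$, consider the tickets and the items that hash to a given block. Their number has mean $(T_i+A_i)a/n_i$, up to the contribution of $x$. By Lemma \ref{lem:count} and \eqref{eq:targets}, this mean is between $1.2a$ and $10a$. So with high probability the number is between $a$ and $20a$, for every block. It follows that level $i$ does not fail, and that $\Gamma(B)\le\polylog N$ for every block $B$ of the previous level. A union bound over the levels and the operations completes the proof, since each operation handles at most one block per level.

\section{The Advanced Coat-Check Algorithm}\label{sec:advanced}

We now prove the main theorem, with bounds on all moments of the running times.

\begin{theorem}\label{thm:main}
There is a strongly history-independent open-addressed hash table that stores up to $M$ keys in $N$ slots, together with two counters, such that for every constant $p\ge1$:
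\begin{itemize}
\item the time taken by any query has $p$-norm $O(1)$;
\item the time taken by any insertion or deletion has $p$-norm $O(\log\epsilon^{-1})$.
\end{itemize}
\end{theorem}

\subsection{Technical Overview: Motivating the Advanced Coat-Check Algorithm}

The basic algorithm already visits only $O(\log\epsilon^{-1})$ levels. Three things prevent it from spending constant time on each.

\paragraph{First bottleneck: keeping the levels full.} With blocks of constant size, a constant fraction of the blocks would receive too few items. We deal with this by building a binary tree of larger blocks over the small ones. A block of $2^j$ slots is the address of about $j^2$ items, which it uses to fill whatever vacancies its children leave. A vacancy survives to height $j$ with probability only $e^{-\Omega(j^2)}$. So an update climbs $O(1)$ steps of each tree in expectation, and yet the whole level is almost always full.

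\paragraph{Second bottleneck: items with large blocks.} About a $j^22^{-j}$ fraction of the items now have a block of $2^j$ slots. If every query scanned its block, the expected cost would be $\sum_jj^2$, which is unbounded. But a large block almost never has a vacancy to fill, in which case all of its items are in its short list. We use the \emph{order} of the list to announce this, so that the scan can be skipped.

\paragraph{Third bottleneck: small levels.} When $\epsilon$ is tiny, the last levels are small, and they fail with noticeable probability. If level $i$ fails, we store all of suffix $i$ naively. This costs time polynomial in $R_i$, and it happens with probability superpolynomially small in $R_i$.

\subsection{The Advanced Coat-Check Algorithm}

Levels, classes, and cores are as in Section \ref{sec:basic}, now with $a=2^{20}$.

\paragraph{Blocks and addresses.} For $i<\ell$ and $20\le j\le\log n_i$, the \defn{tier-$j$ blocks} of level $i$ are its aligned intervals of $2^j$ slots. They form a binary tree, whose leaves (tier $20$) we call \defn{base blocks}. For $j>20$, a class-$i$ item takes each tier-$j$ block as its address with probability $j^2/k_i$. The remaining probability is divided evenly among the base blocks. Since $\sum_{j>20}j^22^{-j}<0.001$ and $k_i\ge3n_i/4$, each base block gets probability between $0.99a/n_i$ and $a/n_i$.

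\paragraph{The canonical layout.} After placing the core of level $i$, we process its blocks from the leaves upward. A base block is \defn{offered} its non-core slots. Any other block is offered the slots that its two children leave vacant. A block $B$ that is offered $h_B$ slots does the following:
\begin{itemize}
\item It stores its $\min\{h_B,K_B\}$ smallest items, in increasing order, in the leftmost offered slots. This leaves $v_B=(h_B-K_B)^+$ \defn{vacancies}.
\item It puts its other $(K_B-h_B)^+$ items in $L_B$, in increasing order if $h_B=0$ and in decreasing order otherwise.
\end{itemize}
Call $B$ \defn{quiet} if $h_B=0$ and $K_B\ge2$. Equivalently, $L_B$ has at least two entries and the first is smaller than the second. Note also that a scan of $B$ reveals which slots were offered to it. They are the ones that hold neither a core item nor an item addressed to a proper descendant of $B$.

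Let $b$ be the first level that fails, with $b=\ell+1$ if there is none. Our second counter stores $b$. Levels before $b$ are laid out as above. For $i\le\min\{b,\ell\}$, the \defn{contents} of suffix $i$ are the lists of level $i-1$ and the items of class at least $i$. If $b\le\ell$, then we write the contents of suffix $b$ into it from left to right. The lists come first, ordered by block and each in its own order, and the other items follow in sorted order. They fit because the earlier levels are full and there are at most $N$ items.

The layout and both counters are functions of the key set and the hash functions, so the table is strongly history independent. For $i\le\min\{b,\ell\}$, the contents of suffix $i$ can be read from the suffix. They in turn determine its layout and the value of $b$. We can therefore \defn{rebuild} suffix $i$, after any single change to its contents, in time $R_i^{O(1)}$.

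\paragraph{Queries.} Let $x$ have class $i$ and address $B$. If $b\le i+1$, scan suffix $\min\{b,i\}$. Otherwise read $L_B$, and then scan $B$ unless it is quiet. These are the only places where $x$ can be. In Subsection \ref{sec:queries}, we arrange the probes in a fixed order.

\paragraph{Updates.} Let $X'=X\cup\{x\}$, where $|X|=M-1$ and $x\notin X$, and let $i_0$ be the class of $x$. Levels before $i_0$ are the same for $X$ and $X'$. The next lemma describes how the later levels differ.

\begin{lemma}\label{lem:chain}
Let $i_0\le i<\ell$, and suppose that no level up to $i$ fails for $X$ or $X'$. There is a block $P_i$ of level $i$, the \defn{pivot}, whose list is one entry longer for $X'$ than for $X$. All other lists of level $i$ are the same for the two sets. Outside $P_i$, so are the non-core slots and their items.
\end{lemma}
\begin{proof}
We use induction on $i$. If $i=i_0$, let $S_i$ be the address of $x$. If $i>i_0$, then $X'$ sends level $i$ exactly one extra ticket $\tau_i$, namely the last ticket of $P_{i-1}$. By Proposition \ref{prop:lp}(a), the core gains exactly one slot, and we let $S_i$ be the base block containing it. In both cases, passing from $X$ to $X'$ increases $K_B-h_B$ by one at $B=S_i$, and it does not affect blocks that do not contain $S_i$.

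Let $P_i$ be the smallest block that contains $S_i$ and has no vacancy for $X$. It exists because the root has none. Walk upward from $S_i$. Each block before $P_i$ has $h_B>K_B$ for $X$. So its list is empty for both sets, and it has one fewer vacancy for $X'$, which increases $K_B-h_B$ by one at its parent. The block $P_i$ has $K_B\ge h_B$ for $X$. So its list grows by one, and it has no vacancy for either set. Its proper ancestors are thus offered the same slots as before.
\end{proof}

We call the blocks from $S_i$ up to $P_i$ the \defn{path} of level $i$. To pass from $X$ to $X'$, or from $X'$ to $X$, we perform the following \defn{step} for $i=i_0,i_0+1,\ldots$. All reads are made from the old layout, and writes are buffered until the end.
\begin{itemize}
\item \textbf{Old Failures:} If $b\le\min\{i+1,\ell\}$, rebuild suffix $\min\{b,i\}$ and stop.
\item \textbf{Core Move:} If $i>i_0$, then we know the old and new lists of $P_{i-1}$. Decode the runs at the homes of its tickets, add or withdraw $\tau_i$, and recompute these runs using the new list. This identifies the slot that joins or leaves the core. If $i=\ell$, stop.
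\item \textbf{Block Move:} Walk upward from $S_i$. For each block, read its list, scan its slots, and compute its new placement and list. End the walk at the first block that has no vacancy in either the old or the new layout, which is $P_i$. As a shortcut, if $i=i_0$ and the old list shows that $S_i$ is quiet, then $S_i$ is offered no slots and is the pivot, so we just compute its new list without scanning.
\item \textbf{New Failures:} If the Core Move would fill the whole level, or the Block Move leaves a vacancy at the root, rebuild suffix $i$ instead and stop.
\end{itemize}
By Lemma \ref{lem:chain} and Proposition \ref{prop:lp}(b), this produces the canonical layout of the new set.

\paragraph{Analysis outline.} Subsection \ref{sec:vac} bounds the probability of a vacancy, and Subsection \ref{sec:runs} bounds the cost of decoding. Both concern a single set $X$, with the conventions of Section \ref{sec:basic}. Subsections \ref{sec:updates} and \ref{sec:queries} then bound the update and query times.

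We will repeatedly use the following observation. If level $i<\ell$ is reached, then $A_i\le R_i<8n_i$. So, conditioned on $\F_i$, the number of items addressed to any fixed family $\mathcal{B}$ of blocks of level $i$ is at most one plus a binomial variable, and
\begin{equation}\label{eq:K}
\Big\|\sum_{B\in\mathcal{B}}K_B\Big\|_p=O\Big(\sum_{B\in\mathcal{B}}j(B)^2\Big),
\end{equation}
where $j(B)$ denotes the tier of $B$.

\subsection{Bounding the number of vacancies}\label{sec:vac}

\begin{lemma}\label{lem:vac}
Condition on $\F_i$, and suppose that level $i<\ell$ is reached and typical. A fixed tier-$j$ block $B$ has a vacancy with probability at most $8e^{-j^2/144}$. It fails to be quiet with probability $O(e^{-\Omega(j^2)})$.
\end{lemma}
\begin{proof}
Suppose $v_B>0$. Let $\T$ be the set of blocks $C\subseteq B$ such that every block from $C$ up to $B$ has a vacancy. This is a subtree rooted at $B$. Each $C\in\T$ satisfies $v_C=h_C-K_C$. If $C$ is not a base block, then $h_C$ is the sum of the vacancy counts of its children in $\T$. Summing over $\T$ gives
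\[
0<v_B=\sum_{\text{base }C\in\T}h_C-\sum_{C\in\T}K_C.
\]
A base block $C\in\T$ contains a non-core slot. So all of the $Y_C$ tickets whose home is the first slot of $C$ are stored in $C$, and $h_C\le a-Y_C$. If $\T$ has $q_0$ base blocks, we conclude that
\[
G_\T:=\sum_{\text{base }C\in\T}Y_C+\sum_{C\in\T}K_C<aq_0.
\]

Now fix a subtree $\T$ rooted at $B$, with $q$ blocks of which $q_0$ are base blocks. We may leave $x$ out of $G_\T$, as this only decreases it. By Lemma \ref{lem:indep}, $G_\T$ is then a sum of independent indicators, one for each ticket and one for each class-$i$ item. Let $\mu$ be its mean. By Lemma \ref{lem:count} and \eqref{eq:targets}, each base block contributes to $\mu$ at least
\[
0.99\,\frac{a}{n_i}(T_i+A_i)\ge0.99\,\frac{a}{n_i}\Big(n_i+t_{i+1}-\frac{n_i}{100}\Big)\ge1.2a.
\]
Every other block $C$ contributes $j(C)^2A_i/k_i\ge j(C)^2/2$. Thus $aq_0\le\frac56\mu$, and $\mu\ge\frac12\sum_{C\in\T}j(C)^2\ge\frac12(j^2+400(q-1))$. By a Chernoff bound,
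\[
\Pr[G_\T<aq_0]\le e^{-\mu/72}\le e^{-j^2/144}\cdot8^{-(q-1)}.
\]
There are at most $4^q$ subtrees with $q$ blocks, and $\sum_{q\ge1}4^q8^{-(q-1)}=8$. This proves the first claim.

The second claim is trivial for $j=20$. For $j>20$, a block that is not quiet either has a child with a vacancy or has $K_B<2$. Since $\E[K_B]\ge j^2/2$, both events have probability $O(e^{-\Omega(j^2)})$.
\end{proof}

Applying the lemma to the root shows that failures are cheap.

\begin{lemma}\label{lem:fail}
The variable that equals $R_b$ if $b\le\ell$, and $0$ otherwise, is tame.
\end{lemma}
\begin{proof}
A level that is reached and typical has $T_i<n_i$. So if $b=i$, then either level $i$ is atypical, or $i<\ell$ and its root has a vacancy. By Lemmas \ref{lem:count} and \ref{lem:vac} and by \eqref{eq:levels}, we get $\Pr[b=i]=O(e^{-\Omega(\log^2R_i)})$. The $R_i$ are distinct integers, so $\sum_iR_i^p\Pr[b=i]=O(1)$.
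\end{proof}

\subsection{Bounding the cost of decoding}\label{sec:runs}

\begin{lemma}\label{lem:run}
Let $i\ge2$, let $B$ be a block of level $i-1$ that is determined by $\F_i$, and fix $r\ge1$. Let $\lambda$ be the length of the run containing $g(B,r)$. Set both $\lambda$ and $W(B,r)$ to $0$ unless level $i$ is reached and $T_i<n_i$. Then $\Pr[\lambda\ge s]=O(e^{-\Omega(s)})$, and $\|W(B,r)\|_p=O(r)$ for every constant $p$.
\end{lemma}
\begin{proof}
We always have $\lambda<n_i$ and $W(B,r)\le n_i^2$. By Lemma \ref{lem:count}, the event that level $i$ is atypical therefore contributes negligibly to both claims. So condition on an $\F_i$ for which level $i$ is reached and typical, and also on the slot $y=g(B,r)$. The tickets other than $(B,r)$ have independent uniform homes.

If $\lambda=s$, then one of the $s$ intervals of length $s$ containing $y$ holds the homes of at least $s-1$ of these tickets. Such an interval contains at most $s/a+1$ home positions, so the expected number is at most $0.8s+a$. A Chernoff bound gives $\Pr[\lambda=s]\le se^{-\Omega(s)}$ for $s\ge20a$. This proves the first claim.

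Let $Y_s$ be the largest rank of a ticket other than $(B,r)$ whose home is within distance $s$ of $y$, or $0$ if there is none. Each ticket has such a home with probability $O((s+1)/n_i)$. The $p$-th powers of the ranks of all tickets sum to at most $\sum_CK_C^{p+1}$, where $C$ ranges over the blocks of level $i-1$. Removing the conditioning and applying \eqref{eq:K} to level $i-1$, we obtain
\[
\E[Y_s^p]\le O\Big(\frac{s+1}{n_i}\Big)\sum_{j\ge20}\frac{n_{i-1}}{2^j}\cdot O(j^{2p+2})=O(s+1).
\]
Since $\lambda$ is tame, so is $\lambda Y_\lambda$, by Proposition \ref{prop:tame}. Finally, $W(B,r)\le1+r+\lambda Y_\lambda$.
\end{proof}

\subsection{Bounding update time}\label{sec:updates}

Let $X$, $X'$, and $x$ be as in Lemma \ref{lem:chain}. We condition on the class $i_0$ of $x$, but let its address be random. The preceding lemmas hold for every address, so they still apply, to both $X$ and $X'$. The tier $j_x$ of the address is tame, since $\Pr[j_x=j]\le2j^22^{-j}$ for $j>20$.

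Let $i_0\le i<\ell$, and suppose that no level up to $i+1$ fails for either set. Let $\Lambda_i$ be the number of slots in $P_i$, except that $\Lambda_{i_0}=0$ if $S_{i_0}$ is quiet for $X$. (It is then quiet for $X'$ too, so the shortcut applies in both directions.) Define
\[
K_i^*=\max_{B\text{ on the path}}K_B,\qquad D_i=\Lambda_i+\sum_{B\text{ on the path}}\Gamma(B),
\]
where $K_B$ and $\Gamma(B)$ are computed for $X'$. In all other cases, including $i=i_0-1$ and $i=\ell$, set these three variables to $0$.

\begin{lemma}\label{lem:pivot}
The variables $\Lambda_i$ and $K^*_i$ are tame.
\end{lemma}
\begin{proof}
Both variables are at most $R_i$. By Lemma \ref{lem:count}, we may therefore ignore the event that level $i$ is atypical. There are two cases.

Suppose first that $i=i_0$, and fix the address of $x$. If $\Lambda_i=2^j$, then either $j=j_x$ and $S_i$ is not quiet for $X$, or $j>j_x$ and the tier-$(j-1)$ block containing $S_i$ has a vacancy for $X$. By Lemma \ref{lem:vac}, each has probability $O(e^{-\Omega(j^2)})$. So $\Lambda_i$ is tame. The path consists of blocks that contain $S_i$ and have tier at most $j_x+\Lambda_i$, which is a tame variable. By \eqref{eq:K}, the tier-$j$ block containing $S_i$ has $\|K_B\|_p=O(j^2)$. Proposition \ref{prop:tame}(b) now shows that $K_i^*$ is tame.

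Suppose next that $i>i_0$. The extra ticket $\tau_i$ is determined by $\F_i$, and it is not issued for $X$. By Lemma \ref{lem:indep}, conditioned on $\F_i$, its home $y$ is independent of the layout of level $i$ for $X$ and of the class-$i$ addresses. Let $\lambda$ be the length of the run containing $y$ for $X'$. The slot that joins the core lies in this run, at or after $y$.

If $\Lambda_i>2^j$ for some $j\ge20$, then the tier-$j$ block containing that slot has a vacancy for $X$. Unless $\lambda>2^j$, this block is either the tier-$j$ block containing $y$ or the cyclically next one. Lemmas \ref{lem:vac} and \ref{lem:run} give $\Pr[\Lambda_i>2^j]=O(e^{-\Omega(j^2)})$, so $\Lambda_i$ is tame.

Let $Y_s$ count the items addressed to blocks that have at most $s$ slots and come within distance $s$ of $y$. There are $O(s/2^j)$ such blocks in tier $j$, so $\|Y_s\|_p=O(s+1)$ by \eqref{eq:K}. Since $K_i^*\le Y_{\lambda+\Lambda_i}$, Proposition \ref{prop:tame}(b) applies again.
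\end{proof}

\begin{lemma}\label{lem:D}
The variable $D_i$ is tame.
\end{lemma}
\begin{proof}
Let $B_0=S_i,B_1,B_2,\ldots$ be the blocks containing $S_i$, in increasing order of size. Each is determined by $\F_{i+1}$. Set $W(B_u,r)=0$ if $B_u$ does not exist. The path has at most $1+\Lambda_i$ blocks, so
\[
D_i\le\Lambda_i+\sum_{u\le\Lambda_i}\ \sum_{1\le r\le K_i^*+1}W(B_u,r).
\]
By Lemmas \ref{lem:run} and \ref{lem:pivot} and Proposition \ref{prop:tame}(b), the inner sum is tame, uniformly in $u$. A second application of the proposition handles the outer sum.
\end{proof}

We can now add up the steps of an update. Let $\beta$ be the first level that fails for $X$ or for $X'$, with $\beta=\ell+1$ if there is none. Call step $i$ \defn{ordinary} if $\min\{i+1,\ell\}<\beta$.

In an ordinary step, the Core Move handles the runs at the tickets of $P_{i-1}$, and the Block Move reads the lists of the path and scans at most $2\Lambda_i$ slots. Every ticket issued for $X$ is also issued for $X'$, so the runs and lists for $X$ are no more expensive than those for $X'$. The step therefore takes time polynomial in $D_{i-1}+D_i$. This is tame, by Lemma \ref{lem:D} and Proposition \ref{prop:tame}(a).

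Steps that are not ordinary occur only if $\beta\le\ell$. There are at most two of them, because the update stops no later than step $\max\{\beta,i_0\}$. They work within suffix $\max\{\beta-1,1\}$, and so they take time $R_\beta^{O(1)}$. This is tame, by Lemma \ref{lem:fail} applied to $X$ and to $X'$.

The time to add or remove an item is thus at most a sum of $\ell+1$ tame variables. By Minkowski's inequality, it has $p$-norm $O(\ell)=O(\log\epsilon^{-1})$. An insertion or a deletion consists of one query, one removal, and one addition, so it remains only to analyze queries.

\subsection{Bounding query time}\label{sec:queries}

Let $x$ have class $i$ and address $B$. The probe sequence of $x$ takes turns among three streams:
\begin{itemize}
\item the slots of the whole array, from right to left;
\item the slots of $B$, from left to right;
\item the slots $g(B,r)+u$, for $r\ge1$ and $u\in\mathbb{Z}$, taken cyclically in level $i+1$ and in increasing order of $r+|u|$.
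\end{itemize}
This sequence depends only on $x$ and the hash functions. We run the query procedure from above. Whenever it needs a slot that has not yet been seen, we advance the sequence until that slot appears.

If $b\le i+1$, then the procedure needs only the last $O(R_b)$ slots of the array. Its running time is then tame, by Lemma \ref{lem:fail}.

Otherwise, reading $L_B$ needs only slots of the third stream with $r\le K_B+1$ and $|u|\le W(B,r)$. These all appear within $O(\Gamma(B)^2)$ probes. So the query takes time polynomial in $\Gamma(B)+\Lambda$, where $\Lambda=0$ if $B$ is quiet and $\Lambda=2^{j_x}$ if it is not.

By Lemmas \ref{lem:count} and \ref{lem:vac}, $\Pr[\Lambda=2^j]=O(e^{-\Omega(j^2)})$, so $\Lambda$ is tame. Since $j_x$ is tame, \eqref{eq:K} shows that $K_B$ is tame. Hence $\Gamma(B)$ is tame, by Lemma \ref{lem:run} and Proposition \ref{prop:tame}(b). None of this depends on whether $x$ is present. The query time is therefore tame, which completes the proof of Theorem \ref{thm:main}.

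\section{A Matching Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Consider any strongly history-independent table that stores up to $M$ keys, one per slot, in $N$ slots, where the universe has at least $2M$ keys. Whatever auxiliary memory it uses, there is an update that moves at least $\frac1{24}\log\epsilon^{-1}-O(1)$ keys in expectation.
\end{theorem}

The proof compares the effect of replacing $k$ keys with that of replacing $2k$ keys. It uses the quadrilateral identity behind Enflo's lower bound for embedding the hypercube \cite{Enf69}. We show that, at every scale $k$, the identity has a large error term.

Fix the random bits. For a set $S$ of $M$ keys, let $F(S)$ be the $0/1$ vector, indexed by pairs (key, slot), that records the layout of $S$. Let $\Delta(k)$ be the average of $|F(S)-F(S')|^2$ over all pairs with $|S\setminus S'|=k$, where $|\cdot|$ is the Euclidean norm.

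For $k\le M/2$, choose uniformly random disjoint sets $A,X_1,X_2,X_3,X_4$, with $|A|=M-2k$ and $|X_u|=k$. For each edge $uv$ of the complete graph on $\{1,2,3,4\}$, let $F_{uv}=F(A\cup X_u\cup X_v)$. The three perfect matchings of this graph give the vectors
\[
G_2=F_{12}+F_{34},\qquad G_3=F_{13}+F_{24},\qquad G_4=F_{14}+F_{23}.
\]
Call a slot \defn{regular} if $G_2$, $G_3$, and $G_4$ agree on all coordinates that involve it.

\begin{lemma}\label{lem:irregular}
At least $2k-5(N-M)$ slots are irregular.
\end{lemma}
\begin{proof}
Consider a regular slot that is occupied in all six layouts. For each key $z$, let $E_z$ be the set of edges $uv$ such that $z$ occupies the slot in $F_{uv}$. By regularity, $E_z$ has the same number of edges in each perfect matching. It is therefore empty, a star with three edges, a triangle, or the whole graph. The sets $E_z$ partition the six edges, and the complement of a star is a triangle. So some $E_z$ contains a triangle, and we charge the slot to this key $z$.

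No vertex lies on all three edges of a triangle, so $z\in A$. Any two triangles share an edge, and $z$ occupies only one slot in each layout, so $z$ is charged only once. Hence there are at most $M-2k$ such slots. At most $6(N-M)$ slots are empty in at least one of the layouts. The other slots are all irregular, and there are at least $N-(M-2k)-6(N-M)$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Expanding the squares verifies that
\begin{align*}
&|F_{12}-F_{34}|^2+|F_{13}-F_{24}|^2+|G_2-G_3|^2\\
&\qquad=|F_{12}-F_{13}|^2+|F_{13}-F_{34}|^2+|F_{34}-F_{24}|^2+|F_{24}-F_{12}|^2.
\end{align*}
Taking expectations gives $2\Delta(2k)+\E|G_2-G_3|^2=4\Delta(k)$. In particular, $\Delta(2k)/(2k)\le\Delta(k)/k$ for every $k\le M/2$.

Now suppose that $k\ge5(N-M)$. By Lemma \ref{lem:irregular}, there are at least $k$ irregular slots. Each contributes at least $2$ to the sum of the three squared distances among $G_2,G_3,G_4$. By symmetry, $\E|G_2-G_3|^2\ge2k/3$, and so
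\[
\frac{\Delta(2k)}{2k}\le\frac{\Delta(k)}{k}-\frac16.
\]
There are at least $\log\epsilon^{-1}-O(1)$ powers of two between $5(N-M)$ and $M/2$. Chaining the inequalities over $k=1,2,4,\ldots$ yields $\Delta(1)\ge\frac16\log\epsilon^{-1}-O(1)$.

If $|S\setminus S'|=1$, then $|F(S)-F(S')|^2$ is two plus twice the number of common keys that change slots. Averaging over the random bits, we find a fixed pair $S,S'$ for which at least $\frac1{12}\log\epsilon^{-1}-O(1)$ keys change slots in expectation. One deletion and one insertion lead from $S$ to $S'$, and one of the two accounts for at least half of these moves.
\end{proof}

\section{Conclusion}

We have determined the cost of strong history independence in open addressing. At load factor $1-\epsilon$:
\begin{itemize}
\item queries can be answered in $O(1)$ expected time;
\item at the same time, updates can be performed in $O(\log\epsilon^{-1})$ expected time;
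\item no history-independent table has asymptotically faster updates.
\end{itemize}

\noindent We leave the following questions open.
\begin{enumerate}
\item Can these bounds be combined with the $O(\log\epsilon^{-1})$ \emph{worst-case} query time of \cite{KK26}?
\item Can the table be resized in place, so that it stays at load factor $1-\epsilon$ and has no need for placeholders?
\item How much independence do the hash functions require?
\item We have made no attempt to optimize constants. Is there a variant with small base blocks that is fast in practice?
\end{enumerate}

\appendix

\section{Proof of Proposition \ref{prop:tame}}\label{app:tame}

Part (a) follows from the inequalities $\|V+V'\|_p\le\|V\|_p+\|V'\|_p$ and $\|VV'\|_p\le\|V\|_{2p}\|V'\|_{2p}$.

For part (b), Markov's inequality applied to $(K+1)^{8p}$ gives $\Pr[K\ge s]=O((s+1)^{-8p})$. By the inequalities of Minkowski and Cauchy--Schwarz,
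\[
\Big\|\sum_{s\le K}Y_s\Big\|_p\le\sum_{s\ge0}\big\|\mathbf{1}_{K\ge s}\,Y_s\big\|_p\le\sum_{s\ge0}\Pr[K\ge s]^{1/(2p)}\,\|Y_s\|_{2p}=\sum_{s\ge0}O\big((s+1)^{-2}\big)=O(1).
\]

\end{document}
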